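# Schoen's compactness conjecture holds for real-analytic metrics in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For smooth metrics, the set of solutions of the Yamabe equation can be noncompact in every dimension $n\ge 25$. We prove that this never happens for real-analytic metrics outside the conformal class of the round sphere. No bound on the energy or the Morse index is assumed.

## 1. Introduction

Let $(M,g)$ be a closed connected manifold of dimension $n\ge3$ with positive Yamabe constant. Put
$$m=\tfrac{n-2}2,\quad p=\tfrac{n+2}{n-2},\quad 2^*=p+1,\quad c_n=\tfrac{n-2}{4(n-1)},\quad L=-\Delta_g+c_nR_g .$$
Schoen conjectured that the set of solutions of
$$Lu=u^p,\qquad u>0, \tag{1}$$
is compact unless $(M,g)$ is conformal to the round sphere.

### Previous results

- Compactness holds for locally conformally flat metrics (Schoen [S]). It holds for $n\le24$ (Khuri–Marques–Schoen [KMS], after Li–Zhu, Druet, Marques and Li–Zhang).
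- In higher dimensions it holds if the Weyl tensor satisfies $|W|+|\nabla W|>0$ (Li–Zhang [LZ]). For $n\le51$ a few more derivatives may be added to this sum; see [GLM].
- Aubin [A] claimed compactness in all dimensions, using a sign theorem for the scalar curvature in conformal normal coordinates. Madani [M] gave a full proof of the sign theorem. The compactness claim is false: Brendle [B2] and Brendle–Marques [BM] found smooth counterexamples for all $n\ge25$.
- For smooth metrics even the volumes can be unbounded (Gong–Li [GL]), and the above conditions on $W$ are sharp (Gong–Li–Matos [GLM]).

These counterexamples use perturbations that vanish to infinite order at a point. We show that analytic counterexamples do not exist.

**Theorem 1.** *Let $(M,g)$ be smooth and not conformal to the round sphere. Suppose every zero of the Weyl tensor has a chart in which some metric conformal to $g$ is real-analytic. Then for each $k$ there is $C$ such that all solutions of (1) satisfy $u\ge C^{-1}$ and $\|u\|_{C^k}\le C$. In particular, Schoen's conjecture holds for all real-analytic metrics.*

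**Corollary 2.** *Under the same hypotheses, the volume $\int u^{2^*}$ takes only finitely many values on the solutions of (1).*

Indeed, the Łojasiewicz–Simon inequality [Si] shows that the volume is locally constant on the solution set.

We use the positive mass theorem in the following form: a complete scalar-flat manifold with one end, asymptotically flat of order greater than $m$, has positive mass unless it is Euclidean. It is due to Schoen–Yau for $n\le7$ and to Witten for spin manifolds. For all dimensions see Brendle–Wang [BW], together with the standard reductions in [LP, §10]. The other external results are stated where they are used.

### Idea of the proof

A bubble with centre $\xi$ and scale $\lambda$ has less energy than the sphere. The classical Pohozaev argument needs this deficit to increase with $\lambda$, which can fail for $n\ge25$.

We move the centre as well, so that every Taylor coefficient $q$ of the rescaled metric grows at the rate $q\log(1/|q|)$. To leading order this multiplies the perturbation of the flat metric by a scalar, so the deficit increases (§4).

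There may be unboundedly many bubbles, and they must be moved together without decreasing their interaction. We build such a motion from elementary motions called cuts (§2). This is the only step that uses analyticity. A reflection argument shows that each cut has the right sign (§6). The errors are controlled in §5, and a Pohozaev identity gives the contradiction (§7).

### Setup

By [KMS] we may assume $n\ge7$. By the Harnack and Schauder estimates it suffices to bound $\max u$. Suppose that $\max u\to\infty$ along a sequence, with maximum points $x_*\to\bar x$. We suppress the index and pass to subsequences freely. Statements hold far enough along the sequence, and $o(1)$ is uniform in all other variables.

After a fixed conformal change, $\det g=1$ in a chart at $\bar x$, and $g$ is analytic there if $W(\bar x)=0$. Define $\varepsilon$ and $\ell$ by
$$u(x_*)=\varepsilon^{-m},\qquad \ell=\log(1/\varepsilon).$$
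Then $u\le C\varepsilon^{-m}$. After unimodular affine changes of bounded distortion, $x_*=0$ and $g(0)=I$. Balls are Euclidean, and $B_r=B(0,r)$.

Fix a smooth nonincreasing function $\zeta$, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. Let $\mathbb H=\{z=(\xi,\lambda):\xi\in\mathbb R^n,\ \lambda>0\}$, with hyperbolic distance $d_{\mathbb H}$. For a vector field $Y$ put $\mathcal D_Y=Y\cdot\nabla+\frac1{2^*}\operatorname{div}Y$. For $v>0$,
$$v^p\,\mathcal D_Yv=\tfrac1{2^*}\operatorname{div}(v^{2^*}Y). \tag{2}$$

## 2. The motion

A *cut* is a ball $D=B(\mathbf c,r)$ together with a conformal Killing field
$$K=y+r^{-1}\big[(b\cdot y)y+\tfrac12(r^2-|y|^2)b\big],\qquad y=x-\mathbf c,\quad |b|\le1 .$$
On $\partial D$ this field is a nonnegative multiple of the outer normal. The same formula with $y=z-\mathbf c$ gives its extension to a Killing field of $\mathbb H$.

A *motion* is a positive measure $\pi$ on the set of cuts. Its *velocity* is
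$$V(z)=\int 1_{|z-\mathbf c|<r}\,K(z)\,d\pi=\big(X(z),\,a(z)\lambda\big).$$
Note that $a\ge0$. We write $X(x)=X(x,0)$. The motion has *density at most $A$* if its $(\mathbf c,r)$-marginal is at most $A\,r^{-n-1}d\mathbf c\,dr$.

**Proposition 3.** *Let $\mathcal Q$ be a fixed finite set of real-analytic functions near $\bar x$. There is $\beta\in(0,\frac1{40}]$ with the following property. For any $t\in[\varepsilon^{20\beta},\varepsilon^\beta]$ there are a vector field $X^*$ on $B_{2t}$ and a motion of density at most $\ell^C$, whose balls lie in $B_{10t}$ and have radii at least $\varepsilon^3$, such that for $\lambda\ge\varepsilon^2$ and $q\in\mathcal Q$,*
$$a(z)=w(z)\log\tfrac1\lambda+o(\ell),\qquad X(z)=w(z)X^*(\xi)+o(\ell)\lambda,\qquad dq(X^*)=q\log\tfrac1{|q|}+o(\ell)\,q .$$
*Here $w(z)=\zeta(|z|/2t)$.*

The density bound implies that $V$ is $\ell^C$-Lipschitz on $\overline{\mathbb H}$, because there are $O(\ell)$ dyadic radii. In particular $|X|\le\ell^Ct$.

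### 2.1 Realizing a smooth field

A *packet* of scale $s$ and amplitude $\alpha$ is a field $P$ on $\mathbb R^n$ with $|\nabla^lP|\le\alpha s^{1-l}$ for $l\le2$.

**Lemma 4.** *For every packet there is a motion of density at most $C\alpha$, with balls in the $s$-neighbourhood of $\operatorname{supp}P$, such that $|X(z)-P(\xi)|\le C\alpha\lambda$ and $a\le C\alpha$.*

*Proof.* Take $s=\alpha=1$. Given $s'\le1$ and functions $\mathsf a\ge|\mathsf b|$ of $\mathbf c$, consider the motion
$$d\pi=\mathsf a\,s'^{-n}d\mathbf c\,(-d\zeta(r/s')),\qquad b=r\mathsf b/(s'\mathsf a).$$
Its boundary velocity is $s'(M_{s'}*\mathsf b+M'_{s'}*\mathsf a)$, where the subscript denotes $L^1$-rescaling and
$$M(y)=\zeta(|y|)\,y\otimes y+\Big(\int_{|y|}^\infty r\zeta(r)\,dr\Big)I,\qquad M'(y)=\zeta(|y|)\,y .$$
The kernel $M$ is even with $\int M=c_0I$, $c_0>0$, and $M'$ is odd.

Put $P_1=P$ and $s_j=Q^{-j}$, with $Q$ large. At step $j$ take $s'=s_j$, $\mathsf b=P_j/(c_0s_j)$ and $\mathsf a=\|\mathsf b\|_\infty\psi_j$. Here $\psi_j$ is a cutoff equal to $1$ on $\operatorname{supp}P_j$ and supported within $2^{-j-1}$ of it. Let $P_{j+1}$ be $P_j$ minus the resulting boundary velocity.

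For $Q\ge8$ we get $\|P_j\|_{C^2}\le C_1^j$, with $C_1$ independent of $Q$. By the parities of the kernels, $\alpha_j=\|P_j\|_\infty/s_j$ satisfies
$$\alpha_{j+1}\le CQ(C_1/Q)^j+CQ(2/Q)^j\alpha_j .$$
Hence $\sum\alpha_j<\infty$ for $Q$ large. The $j$-th motion has density and Lipschitz constant $O(\alpha_j)$. The sum of these motions has the required properties. ∎

### 2.2 Stratification

Discard the functions in $\mathcal Q$ that vanish identically. Extend the others to a small ball $\Omega\subset\mathbb C^n$ about $\bar x$, and let $Z$ be the zero set of their product.

Mostowski's theorem [Mo], in the form [P, Prop. 1.5], gives analytic sets
$$\emptyset=S_{-1}\subset S_0\subset\dots\subset S_{n-1}=Z\subset S_n=\Omega$$
with two properties. Each $S_k\setminus S_{k-1}$ is empty or a complex $k$-manifold. A field tangent to the strata, defined on a set between $S_{k-1}$ and $S_k$, extends to such a field on $\Omega$, with its Lipschitz norm (including the supremum) multiplied by at most $C$. We may assume that every nonempty $S_k$ contains $\bar x$. Our affine changes affect only the constants.

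For $x\in S_k\setminus S_{k-1}$, let $T_x$ be the tangent space and $P_x$ the orthogonal projection onto it. Put $d(x)=\min(1,\operatorname{dist}(x,S_{k-1}))$. Let $\mathcal E(x)\subset T_x$ be the set of values at $x$ of fields tangent to the strata with supremum and Lipschitz constant at most $1$. By the extension property, $\mathcal E(x)$ contains the ball of radius $c\,d(x)$ in $T_x$.

Let $\|\cdot\|_{x,\rho}$ be the gauge of the convex set $\mathcal E(x)+\{|v|\le\rho\}$. It is nonincreasing in $\rho$, while $\rho\|v\|_{x,\rho}$ is nondecreasing. Moreover,
$$|P_x^\perp v|\le\rho\|v\|_{x,\rho}\le|v|,\qquad \|v\|_{y,\rho+|x-y|}\le\|v\|_{x,\rho},\qquad \|P_xv\|_{x,0}\le C\|v\|_{x,d(x)} . \tag{3}$$

**Lemma 5.** *For $x$ near $\bar x$ there are vectors $\Theta(x)\in T_x$ such that, for $q\in\mathcal Q$:*

- *(a) $|dq(v)|\le C|q(x)|\,\|v\|_{x,0}$ for $v\in T_x$;*
- *(b) $|dq(\Theta)-q\log(1/|q|)|\le C|q|$;*
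- *(c) $\|\Theta(x)-\Theta(y)-(x-y)\log(1/|x-y|)\|_{x,|x-y|}\le C$;*
- *(d) $\|\Theta(x)\|_{x,0}\le C\log(e/d(x))$.*

*Proof.* (a) Estimates of this type occur in Parusiński's work; we give a proof. We may assume $q(x)\neq0$ and $v\in\mathcal E(x)$. Let $\nu(y)$ be a unit complex conormal of $\{q=0\}$. Then $|\nu(y)\cdot v|\le|x-y|$ for almost every $y$ in that set.

By the Poincaré–Lelong formula, $\partial_j\bar\partial_l\log|q|$ is a bounded multiple of $\nu_j\bar\nu_l\,\mathcal H^{2n-2}|_{\{q=0\}}$. Inverting the Laplacian in $\Delta\partial_j\log|q|=4\sum_l\partial_l\partial_j\bar\partial_l\log|q|$ gives
$$\frac{|dq(v)|}{|q(x)|}\le C+C\int_{\{q=0\}}\frac{|\nu(y)\cdot(y-x)|}{|x-y|^{2n-1}}\,d\mathcal H^{2n-2}(y).$$
Let $\varsigma(r)$ be the supremum of $|\nu\cdot(y-x)|/r$ over regular points with $|y-x|=r$. This is a globally subanalytic family, so the number of monotonicity intervals is bounded uniformly in $x$ [DM]. Since $\{q=0\}$ has volume $O(r^{2n-2})$ in balls of radius $r$, the integral is at most $C+C\int\varsigma\,dr/r$.

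Choose subanalytically a regular point $y=x+r\theta(r)$ that attains at least half the supremum. From $\nu\cdot y'=0$ we get $\varsigma\le2r|\theta'|$. The curves $\theta$ form a bounded subanalytic family, so their lengths are uniformly bounded. This proves (a).

(b), (c). Consider tuples $(x_1,\dots,x_N)$ with $N\le2n+2$. Apply Hironaka's principalization theorem [BiM] to the ideals generated by each $x_i-x_j$, by each $q(x_i)$, and by the equations of each $S_k$ in each $x_i$. This gives a proper surjection from a manifold on which all these ideals are locally generated by monomials in coordinates $y_l$.

Push forward $\sum_l y_l\log(1/|y_l|)\,\partial_l$ from a preimage of the tuple. This vector is tangent to every coordinate hyperplane through the preimage. It sends a monomial $y^\alpha$ to $y^\alpha\log(1/|y^\alpha|)$. We therefore obtain bounded vectors $\Theta_i\in T_{x_i}$ that satisfy (b) and
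$$\Theta_i-\Theta_j=(x_i-x_j)\log(1/|x_i-x_j|)+O(|x_i-x_j|).$$

For each $x$ fix a nearest point $x'$ of the next lower skeleton, if that is nonempty. Define $\Theta(x)$ using the chain $(x,x',x'',\dots)$.

Two assignments as above on this chain differ by vectors $v(\cdot)$ with $v(x)\in T_x$ and $|v(x)-v(x')|\le Cd(x)$. Induction along the chain, using (3), gives $\|v(x)\|_{x,0}\le C$. Comparing with an assignment on the union of the chains of $x$ and $y$ gives (c).

(d) We use induction on the stratum; the lowest one is clear. Let $l$ be least with $\operatorname{dist}(x,S_l)\le3^{n-l}d(x)$, and let $y$ be a nearest point of $S_l$. Then $y$ lies in a lower stratum, $|x-y|\asymp d(x)$, and $d(y)\ge d(x)$. Now apply (c) and (3). ∎

### 2.3 Construction of $X^*$

Take the least $k$ such that $\operatorname{dist}(0,S_k)\le\varepsilon^{40\beta}$ along a subsequence, for some fixed $\beta\in(0,\frac1{40}]$. Let $x_0\in S_k$ be a nearest point. By minimality,
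$$\Lambda:=\log(e/d(x_0))=o(\ell).$$

Call a field $X$ *adapted* to a function $\rho\ge0$ if the following hold wherever $\rho=\rho(x)>0$:

- (A) $\|X-\Theta\|_{x,\rho}\le C\Lambda$;
- (B) $\|(dX-\log(1/\rho))v\|_{x,\rho}\le C\Lambda$ for $|v|\le\rho$;
- (C) $|\bar\partial X|\le C\Lambda$, and $|\nabla^lX|\le C_l\Lambda\rho^{1-l}$ for $l\ge2$.

This notion is unchanged when $\rho$ is replaced by a comparable function.

We construct continuous fields $X_k$ adapted to $\rho_k=\operatorname{dist}(\cdot,S_k\cup\{x_0\})$. They are defined on a complex ball of radius $Ct$, which we halve at each stage. By Lemma 5(c),(d), we can start with
$$X_{-1}(x)=\Big(\log\frac1t+\int_0^t\zeta\Big(\frac{|x-x_0|}s\Big)\frac{ds}s\Big)(x-x_0).$$

**Sheets.** Given $X_{k-1}$, cover $\{\rho_{k-1}>0\}$ by Whitney balls $B$ of radius $r=c\rho_{k-1}$, with $c$ small. On $S_k$ near $B$, (3) gives $|P_y-P_{y'}|\le C|y-y'|/\rho_{k-1}$.

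Hence $S_k\cap10B$ is covered by disjoint sheets $\Sigma_1,\dots,\Sigma_{N}\subset S_k$. They are graphs of holomorphic maps $\theta_j$ with small gradient, over a common $k$-dimensional ball of radius $100r$. Their number is bounded, by the volume bound for analytic sets. Also $|\nabla(\theta_i-\theta_j)|\le C|\theta_i-\theta_j|/r$, so each $|\theta_i-\theta_j|$ is comparable to a constant.

Put $\varrho_j=\min(r,\operatorname{dist}(\cdot,\Sigma_1\cup\dots\cup\Sigma_j))$. On $\Sigma_j$ the function $\varrho_{j-1}$ is comparable to a constant. Let $r_j$ be a small fixed multiple of that constant. In the tube of radius $r_j$ about $\Sigma_j$, let $y=y(x)$ be the nearest point of $\Sigma_j$ and put $\mathbf n=x-y$. Inside the tube $\varrho_{j-1}\asymp r_j$ and $\varrho_j=|\mathbf n|$. Outside it $\varrho_j\asymp\varrho_{j-1}$.

**Adding one sheet.** Start with $X^0=X_{k-1}$ on $4B$. Shrinking the domain by $r_j$ at step $j$, define
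$$X^j=X^{j-1}-\zeta(|\mathbf n|/r_j)\,P_y^\perp X^{j-1}(y)+\Big(\int_0^{r_j}\psi(|\mathbf n|/s)\frac{ds}s\Big)\mathbf n, \tag{4}$$
where
$$\psi(\tau)=\int_{\mathbb R^{2k}}\zeta\big(\sqrt{\tau^2+|v|^2}\big)dv\Big/\int_{\mathbb R^{2k}}\zeta(|v|)\,dv .$$
We claim that if $X^{j-1}$ is adapted to $\varrho_{j-1}$, then $X^j$ is adapted to $\varrho_j$.

By (A) and (3), $|P_y^\perp X^{j-1}(y)|\le C\Lambda r_j$. By (C), on a ball of radius comparable to $r_j$ the field $X^{j-1}$ is a complex affine map $A$ plus a remainder whose $l$-th derivatives are $O(\Lambda r_j^{1-l})$ for all $l\ge0$. Write $A=(A',A'')$ in graph coordinates. The normal component $A''-d\theta_j(A')$ is holomorphic on $\Sigma_j$ and is $O(\Lambda r_j)$. By Cauchy's estimates, the middle term of (4) has $l$-th derivatives $O(\Lambda r_j^{1-l})$.

The last term of (4) equals $\log(r_j/|\mathbf n|)\mathbf n+O(|\mathbf n|)$. Its differential is $\log(r_j/|\mathbf n|)(I-P_y)+O(1)$, and its higher derivatives are $O(|\mathbf n|^{1-l})$. This gives (C). It also gives (B), because $\|P_yv\|_{x,|\mathbf n|}\le C|\mathbf n|/r_j$ for $|v|\le|\mathbf n|$.

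On the sheet $X^j=P_yX^{j-1}$, so $\|X^j(y)-\Theta(y)\|_{y,0}\le C\Lambda$ by (3). Taylor's formula and (B) for $X^{j-1}$ give
$$\|X^j(x)-X^j(y)-\mathbf n\log(1/|\mathbf n|)\|_{x,|\mathbf n|}\le C\Lambda .$$
With Lemma 5(c) this gives (A), and the claim is proved.

**Gluing.** Let $X_B=X^N$, which is adapted to $\rho_k$ on $2B$. Put $X_k=X_{k-1}+\sum_B\chi_B(X_B-X_{k-1})$, where $(\chi_B)$ is a Whitney partition of unity. The difference $X_B-X_{k-1}$ is $O(\Lambda r)$, and its differential is $O(\Lambda+\log_+(r/\rho_k))$. So the terms in which $\chi_B$ is differentiated respect (B) and (C), and $X_k$ is adapted to $\rho_k$.

We also carry out the stage $k=n$. There $\mathbf n=0$ and the field does not change, but this stage will contribute to $a$.

By (A) for $X_{n-1}$ and (3), we have $\|X_n-\Theta\|_{x,0}\le C\Lambda$ off $Z\cup\{x_0\}$. Lemma 5(a),(b) and continuity give $dq(X_n)=q\log(1/|q|)+O(\Lambda|q|)$. Since $q$ is real, the same holds on $\mathbb R^n$ for $X^*=\operatorname{Re}X_n$. By construction, $X^*=\log(1/t)\,x+O(\Lambda t)$.

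### 2.4 Proof of Proposition 3

The field $wX^*$ is the real part of a sum of three kinds of terms:

1. the top term $\log(1/t)\,w(x)\,x$;
2. packets of amplitude $C\Lambda$, namely $-\log(1/t)\,w\,x_0$ and $w\chi_B$ times the middle terms of (4);
3. terms $\int_0^{r_j}\omega(x)\,\psi(|\mathbf n|/s)\,\mathbf n\,ds/s$ with $\omega=w\chi_B$.

The integral in $X_{-1}$ is of the third kind, with sheet $\{x_0\}$, $r=r_j=t$ and $\omega=w$. The regions affected by these terms have bounded overlap. We realize the packets by Lemma 4.

For $\mathbf c\in\mathbb C^n$, the field $\zeta(|z-\mathbf c|/s)(z-\operatorname{Re}\mathbf c)$ is the velocity of a superposition of cuts with $b=0$. We always average it over real translations of $\mathbf c$ of length at most $s/\ell$. This gives the required density bound. It changes the $l$-th derivatives of the field by $O(s^{1-l}/\ell)$.

For the top term take $\mathbf c=0$, $s=2t$ and weight $\log(1/t)$. The error due to averaging is a packet of bounded amplitude, which we cancel by Lemma 4.

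For a term of the third kind and $s\in[\varepsilon^3,r_j]$, integrate over $\mathbf c\in\Sigma_j$ against
$$\omega(\mathbf c)\,d\mathcal H^{2k}(\mathbf c)\Big/\Big(s^{2k}\int_{\mathbb R^{2k}}\zeta(|v|)\,dv\Big).$$
If $\Sigma_j$ were flat and $\omega$ constant, then before averaging we would get $a=\omega\,\psi\big(\sqrt{|\mathbf n|^2+\lambda^2}/s\big)$ and $X=a\operatorname{Re}\mathbf n$. The tangential part cancels by symmetry.

At scale $s$, the sheet is flat and $\omega$ is constant up to errors $O(s/r)$ in every $C^l$. So the boundary error is a packet of amplitude $O(s/r+1/\ell)$, and the error in $a$ has the same size. This quantity has bounded integral against $ds/s$. We again cancel the packets by Lemma 4.

Integrating in $s$, we reproduce the term up to $O(\lambda)$ at any height $\lambda\ge\varepsilon^2$. Its contribution to $a$ is
$$\omega(\xi)\log\frac{\max(\lambda,\varrho_{j-1}(\xi))}{\max(\lambda,\varrho_j(\xi))}+O(1).$$
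These contributions telescope, and $\rho_n=0$. In total,
$$X(z)=w(z)\log\tfrac1t\,\xi+w(\xi)\big(X^*(\xi)-\log\tfrac1t\,\xi\big)+O(\Lambda\lambda),$$
$$a(z)=w(z)\log\tfrac1t+w(\xi)\log_+\tfrac t\lambda+O(\Lambda).$$
Since $|w(z)-w(\xi)|\le C\lambda/t$, the stated formulas follow. Finally, discard the cuts of radius below $\varepsilon^3$. They do not affect heights $\lambda\ge\varepsilon^2$. ∎

## 3. Bubbles

From now on $T=\varepsilon^\beta$. Let $G$ be the Green's function of $L$, let $G_0$ be the Euclidean one, and let $d=d(x,y)$ be the Riemannian distance. We use the standard estimates $G\asymp d^{2-n}$ and $|\nabla^lG|\le Cd^{2-n-l}$. For $x,y\in B_r$ we also have
$$|G-G_0|+|x-y|\,|\nabla(G-G_0)|\le CrG_0,\qquad|(\nabla_x+\nabla_y)G|\le CG_0 . \tag{5}$$
The mean over a ball of the potential of a positive measure is at most $C$ times its infimum there.

Put $\mu=u^pdv$, so that $u=G\mu$. On a ball $B$ of radius $r$ we have $u\ge cr^{2-n}\mu(B)$. Integrating the $p$-th power of this inequality, and then using Hölder's inequality, gives
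$$\mu(B)\le Cr^m,\qquad |B|^{-1}\textstyle\int_Bu\le Cr^{-m}. \tag{6}$$

The flat bubble is
$$\bar U_z(x)=(n(n-2))^{m/2}\Big(\frac\lambda{\lambda^2+|x-\xi|^2}\Big)^m .$$
Every positive solution of $-\Delta v=v^p$ on $\mathbb R^n$ has this form [CGS]. Define $U_z$ on $M$ by the same formula, with $|x-\xi|$ replaced by the multiple of $G(\xi,x)^{-1/(n-2)}$ that is asymptotic to $d(\xi,x)$.

Write $\langle x\rangle=\lambda+d(x,\xi)$. If $0\le\psi\le CU_z^p$, then Hölder's inequality, with an exponent close to $1$ on the kernel, gives
$$\int d(x,y)^{1-n}\big(\langle x\rangle+\langle y\rangle\big)\psi(y)\,dv(y)\le C\Big(\int U_z\psi\Big)^{c}U_z(x), \tag{7}$$
with $c=c(n)>0$. Treating $d(x,\xi)\le\lambda^{1/2}$ and $d(x,\xi)\ge\lambda^{1/2}$ separately, the Green's function estimates show that $v=G(U_z^p)-U_z$ satisfies $|v|+\langle x\rangle|\nabla v|\le C\lambda^{1/2}U_z$.

Define the *excess*
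$$e(z)=\int U_z\,|u^p-U_z^p|\,dv .$$
We will use the following criterion.

(∗) If rescalings $r^mu(x+r\,\cdot)$ with $x,r\to0$ converge in $L^p_{\rm loc}$ to a flat bubble, then the corresponding points $z$ have $e(z)\to0$.

Indeed, in rescaled variables $\int_{|y|>\rho}U_z\,d\mu\le C\inf_{B_\rho}u$, and this is at most $C\rho^{2-n}$ in the limit.

Let $\delta>0$ be small, and consider the set $\{z:|z|\le T,\ e(z)\le\delta\}$. Its points have $\lambda\ge c\varepsilon$. We have
$$\int\min(U_z,U_{z'})\,|U_z^p-U_{z'}^p|\le e(z)+e(z').$$
So two of its points have hyperbolic distance either at most $1$ or at least $D_\delta$, where $D_\delta\to\infty$ as $\delta\to0$. In each of the resulting classes choose a minimizer $z_i$ of $e$. We call these finitely many points the *bubbles*. By (∗), one of them has $|z_i|\asymp\lambda_i\asymp\varepsilon$.

Write $U_i=U_{z_i}$ and $e_i=e(z_i)$, and define
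$$\chi_i=\zeta(2u/U_i-2),\qquad\mu_i=\chi_i\mu,\qquad u_i=G\mu_i,\qquad I_i=\int U_i\,d(\mu-\mu_i).$$
Thus $\chi_i=1$ where $u\le\frac54U_i$, and $\chi_i=0$ where $u\ge\frac32U_i$. The number $I_i$ measures the interaction of the bubble with everything else.

**Lemma 6.** *For small $\delta$ the $\chi_i$ have disjoint supports. With constants independent of $\delta$:*

- *(i) $|u_i-U_i|+\langle x\rangle|\nabla(u_i-U_i)|\le C(e_i^c+\lambda_i^{1/2})U_i$;*
- *(ii) $c\exp(-m\,d_{\mathbb H}(z_i,z_j))\le I_i\le Ce_i$ for $j\ne i$;*
- *(iii) $\int_{\{\chi_i<1\}}U_i^{2^*}\le CI_i^{n/(n-2)}$ and $\|Lu_i-u_i^p\|_{L^{2n/(n+2)}}\le CI_i^{p/2}$;*
- *(iv) $\int|\nabla\chi_i|\,u^{2^*-1/m}\le CI_i^{1+1/(n-2)}$.*

*In particular, $u\le2u_i$ where $\chi_i>0$, and $u\le C(u-u_i)$ where $\chi_i<1$.*

*Proof.* We have $|\chi_iu^p-U_i^p|\le C\min(U_i^p,|u^p-U_i^p|)$ and $(1-\chi_i)u^p\le C|u^p-U_i^p|$. With (7), these give (i) and $I_i\le Ce_i$.

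For a large fixed $\rho$, restrict $\mu_i$ to $B(\xi_i,\rho\lambda_i)\cap\{u\ge U_i/2\}$. By (7), its potential is still at least $0.9\,U_i$. These restricted measures are mutually singular once $D_\delta$ is large. Hence $u\ge0.9(U_i+U_j)$, which gives disjointness. The lower bound in (ii) follows from $I_i\ge\int U_i\,d\mu_j$.

Now drop the index. Put $v=u-u_i$, $\hat\mu=U(\mu-\mu_i)$, $\mathfrak v=U^{2^*}dv$ and $\hat d=\lambda d/(\langle x\rangle\langle y\rangle)$. Then $\hat\mu$ has mass $I$, and
$$\frac vU\le C\int\hat d^{\,2-n}d\hat\mu,\qquad U^{-1/m}\frac{|\nabla v|}U\le C\int\hat d^{\,1-n}d\hat\mu+C\frac{\langle x\rangle}\lambda\frac vU .$$
The sets $\{\hat d(\cdot,y)<s\}$ and $\{\lambda/\langle x\rangle<s\}$ have $\mathfrak v$-measure at most $Cs^n$. Hence $\mathfrak v\{v>sU\}\le C(I/s)^{n/(n-2)}$. This gives (iii), because $|Lu_i-u_i^p|\le CU^{p-1}\min(v,U)$ and $\frac{2n}{n+2}>\frac n{n-2}$.

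On the set $A=\{\frac54<u/U<\frac32\}$ we have $v\asymp U$ and $|\nabla\chi|\le C(|\nabla v|/U+1/\langle x\rangle)$. So the integral in (iv) is at most $CI\,\mathfrak v(A)^{1/n}+C\,\mathfrak v(A)^{1-1/n}$. This proves (iv). ∎

## 4. Moving one bubble

Conformal normal coordinates [LP] give charts $\Phi_\xi$ with $\Phi_\xi(0)=\xi$ and $d\Phi_\xi(0)=g(\xi)^{-1/2}$. The unimodular multiple of $\Phi_\xi^*g$ is $g_\xi=\exp h_\xi$, where
$$\operatorname{tr}h_\xi=0,\qquad h_\xi=O(|x|^2),\qquad h_\xi(x)x=O(|x|^n).$$
The construction solves finitely many linear equations and the geodesic equation. It is therefore smooth in $\xi$, and analytic when $g$ is.

Let $H=H_\xi=\sum_{2\le|\alpha|\le m}h_\alpha(\xi)x^\alpha$ be the Taylor polynomial of $h_\xi$. Put $\omega_\alpha=\lambda^{|\alpha|}$ for $|\alpha|<m$, and $\omega_\alpha=\lambda^m\sqrt{\log(1/\lambda)}$ for $|\alpha|=m$. Define
$$N(H)^2=\sum|h_\alpha|^2\omega_\alpha^2,\qquad f(z)=N(H_\xi)^2+\lambda^{2m},\qquad f_i=f(z_i).$$

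Let $W'$ be the linearized Weyl operator at the flat metric. It annihilates the trace-free Lie derivatives of that metric. By [B1, Prop. 7], it is injective on trace-free polynomials of the above form with $H(x)x=0$.

Let $V=(X,a\lambda)$ be a velocity at $z$. Define a field $Y^0$ near $\xi$, and the induced variation of the metric, by
$$Y^0(\Phi_\xi(x))=\partial_s|_{0}\,\Phi_{\xi+sX}(e^{as}x),\qquad\dot h=X\cdot\partial_\xi h+a\,x\cdot\nabla h .$$
Then $\partial_s|_0\exp(h+s\dot h)$ is the trace-free part of $\mathcal L_{Y^0}g_\xi$.

Take $a=0$ in this identity, and apply $W'$ to its homogeneous part of degree $|\alpha|$. Injectivity gives $|\partial_\xi h_\alpha|\le C\sum_{|\alpha'|\le|\alpha|+1}|h_{\alpha'}|$. Hence
$$\lambda\,N(\partial_\xi H)\le C\sqrt f . \tag{8}$$

For a small fixed $\sigma$, put $\zeta_1=\zeta(|x|/\sigma)$ and $\zeta_2=\zeta(|x|/2\sigma)$ in the chart $\Phi_\xi$. For a bubble $z_i$ with velocity $V$, define
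$$Y_i=\zeta_1Y^0,\qquad\mathcal S_i=\int\mathcal D_{Y_i}u_i\,d\mu_i .$$

**Proposition 7.** *One can fix $\sigma$ so that the following hold for small $\delta$.*

- *(a) $|\mathcal S_i|\le C\big(N(\dot H)+(|X|+|a|)\sqrt{f_i}\big)\big(\sqrt{f_i}+I_i^{p/2}\big)$.*
- *(b) If $|z_i|\le T/10$, then $e_i\le C(I_i^{1/2}+\lambda_i^{1/2})$.*
- *(c) Suppose that $e_i\to0$, $X\to0$, $a=w+o(1)$ and $N(\dot H-w\vartheta H)=o(\sqrt{f_i})$, where $w\in[0,1]$ and $\vartheta\in[1,m]$. Then*
$$\mathcal S_i\ge(cw-o(1))f_i-C\sqrt{f_i}\,I_i^{p/2}.$$

The positivity in (c) comes from the second variation of the total scalar curvature at the sphere, as in Brendle's test function [B1].

*Proof.* Work in the chart $\Phi_\xi$, and transform $u_i$ as a conformal density. Let $\mathsf E_g(v)=\int vL_gv$. Diffeomorphism and conformal invariance give
$$\mathcal S_i=-\tfrac12\,\partial_s|_0\,\mathsf E_{g_\xi+s(\mathcal L_{Y_i}g_\xi)^\circ}(u_i)=\mathcal S_{\rm in}+\mathcal S_{\rm out},$$
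where $\circ$ denotes the trace-free part. With $\hat g=u_i^{4/(n-2)}g_\xi$, the two terms are
$$\mathcal S_{\rm in}=-\tfrac12\,\partial_s|_0\,\mathsf E_{\exp(h+s\zeta_1\dot h)}(u_i),\qquad\mathcal S_{\rm out}=c_n\int u_i^2\,\mathrm{Ric}_{\hat g}^\circ(\nabla\zeta_1,Y^0)\,dx .$$
After one integration by parts, $\mathsf E$ involves only first derivatives of the metric and of the function.

*Step 1: the outer term.* By Lemma 6(i), $|\mathcal S_{\rm out}|\le C_\sigma(|X|+|a|)\lambda^{2m}$. If $H_{\bar x}\ne0$, then $\lambda^{2m}=o(f)$, and this term is harmless in (c).

Suppose $H_{\bar x}=0$. Then $h_{\bar x}=O(|x|^{m+1/2})$. The normalized Green's function at $\bar x$ is $|x|^{2-n}(1+O(|x|^{m+1/2}))$, with corresponding derivative bounds. It defines a scalar-flat, asymptotically flat metric. Its mass is positive because $M$ is not the conformal sphere.

The mass is a positive multiple of $-\lim_{r\to\infty}\int_{S_r}\mathrm{Ric}(r\partial_r,\nu)$; see [MT]. In case (c), $\lambda^{-m}u_i$ converges in $C^1$, away from the pole, to a multiple of this Green's function. Inversion sends $x\cdot\partial_x$ to $-r\partial_r$, and $\nabla\zeta_1$ points towards the end. Therefore $\mathcal S_{\rm out}\ge(cw-o(1))\lambda^{2m}$, with $c$ independent of small $\sigma$.

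*Step 2: linearization.* Let $\bar U=\bar U_{(0,\lambda)}$. For functions and for matrix fields, use the norms
$$\|\phi\|=\|\nabla\phi\|_{L^2},\qquad[k]^2=\int\bar U^2\big(|\nabla k|^2+\langle x\rangle^{-2}|k|^2\big).$$
By Hardy's inequality, $[k]$ is equivalent to the $H^1$ norm of the endomorphism $k$ on the round sphere defined by $\bar U$.

Put $h_0=\zeta_1H$. Direct integration gives
$$[h_0]\le CN(H),\qquad[\zeta_2h-h_0]\le(C\sigma^{1/2}+o(1))\sqrt f,\qquad[\zeta_1(\dot h-\dot H)]\le C\sigma^{1/2}(|X|+|a|)\lambda^m .$$

Put $\tilde g=\exp(\zeta_2h)$ and $\tilde u=\zeta_2u_i+(1-\zeta_2)\bar U$. Lemma 6(i),(iii) gives
$$\|L_{\tilde g}\tilde u-\tilde u^p\|_{\dot H^{-1}}\le CI^{p/2}+\theta\sqrt f .$$
The last term comes from the annulus $\sigma/2\le|x|\le2\sigma$. In general $\theta=C_\sigma$. In case (c) we may take $\theta=C\sigma^{1/2}+o(1)$, by the two alternatives in Step 1.

Write $\tilde u=U'+\phi$, where $U'$ is the nearest flat bubble in $\|\cdot\|$. The kernel of $-\Delta-pU'^{p-1}$ is the tangent space to the family of bubbles, and $\phi$ is orthogonal to it. Hence
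$$\|\phi\|\le C(1+\theta)\sqrt f+CI^{p/2}.$$
Lemma 6(i) also gives $|\phi|+\langle x\rangle|\nabla\phi|\le C(e_i^c+\sigma+o(1))\bar U$.

Let $z'\in\mathbb H$ correspond to $U'$ under the chart. Then $e(z')\le C(I+I^{p/2}+\|\phi\|+\lambda^{1/2})$. The minimality of $e_i$ gives (b).

Expand the integrand of $\mathcal S_{\rm in}$ in the pointwise small quantities $h$, $\langle x\rangle\nabla h$, $\phi/\bar U$ and $\langle x\rangle\nabla\phi/\bar U$. The constant term integrates to zero, because the round metric is Einstein. The linear term gives a bounded bilinear form
$$\mathsf B(h,\phi;k)=\frac{c_n}2\int_{S^n}\big\langle(\mathrm{Ric}^\circ)'(h,\phi),\,k\big\rangle,\qquad k=\zeta_1\dot h .$$
The remainder is at most $C(e_i^c+\sigma+o(1))([\zeta_2h]+\|\phi\|)[k]$. This proves (a).

*Step 3: positivity.* On the sphere defined by $U'$, write $h_0$ as a transverse traceless tensor $h^{TT}$ plus the trace-free Lie derivative of the metric along a field $Y'$. Add a conformal Killing field to $Y'$ so that $\phi_0=\mathcal D_{Y'}U'$ is orthogonal to the kernel.

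The pair $(h_0,\phi_0)$ varies the round metric by $h^{TT}$ plus a Lie derivative. So it solves the linearized equation. In case (c) it follows that
$$\|\phi-\phi_0\|\le(C\sigma^{1/2}+o(1))\sqrt f+CI^{p/2}.$$
On transverse traceless tensors $(\mathrm{Ric}^\circ)'=\frac12(\nabla^*\nabla+2\kappa_0)$, where $\kappa_0>0$ is the sectional curvature. Hence $\mathsf B(h_0,\phi_0;h_0)\ge c[h^{TT}]^2$.

On each annulus $\{r<|x|<2r\}$ with $\lambda\le r\le\sigma/4$ we have $W'(h^{TT})=W'(H)$. By injectivity in finite dimensions and scaling, the mean of $|h^{TT}|^2$ on the annulus is at least $c\sum|h_\alpha|^2r^{2|\alpha|}$. Summing over dyadic $r$ with weights $(\lambda/r)^{2m}$ gives $[h^{TT}]^2\ge cN(H)^2$. Therefore
$$\mathcal S_{\rm in}\ge cwN(H)^2-(Cw\sigma^{1/2}+o(1))f-C\sqrt f\,I^{p/2}.$$
Adding Step 1 and fixing $\sigma$ small proves (c). ∎

## 5. Control of the interactions

For a set $\mathcal J$ of bubbles, put
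$$\mu'=\mu-\sum_{j\in\mathcal J}\mu_j,\qquad u'=G\mu',\qquad E_{\mathcal J}(B)=\int_Bu\,d\mu' .$$
We write $E$ when $\mathcal J$ contains all bubbles. Let
$$\mathcal A(B)=\{i:B(\xi_i,20\lambda_i)\subset B\},\qquad\mathfrak f(B)=\sum_{i\in\mathcal A(B)}f_i .$$

**Proposition 8.** *Fix a sufficiently small $\eta>0$. For every $\gamma>0$ one can fix $\delta$ and $A$ so that, for $r\le T^4$,*
$$\sum_{i\in\mathcal A(B_r)}I_i\le\varepsilon^{-3\gamma}\,\mathfrak f(B_{Ar}),\qquad E(B_r)\le\eta+\varepsilon^{-3\gamma}\,\mathfrak f(B_{Ar}).$$

*Proof.* The constants in Steps 1 and 2 do not depend on $\delta$.

*Step 1: small energy.* Take concentric balls $B\subset B'$ of radii $r<r'$. Split $u$ into $\sum_{\mathcal J}u_j$ and the potentials of $\mu'$ inside and outside $B'$. Apply the Hardy–Littlewood–Sobolev inequality to the inside part. Compare the outside part with its infimum. This gives
$$E_{\mathcal J}(B)\le C\sum_{\mathcal J}I_j+CE_{\mathcal J}(B')^{1+2/n}+C\Big(\frac{r'}{r'-r}\Big)^n\mu'(B)\inf_{B'}u' . \tag{9}$$
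If $E_{\mathcal J}(2B)\le2\eta$, the usual iteration over intermediate radii absorbs the second term:
$$E_{\mathcal J}(B)\le C\sum_{\mathcal J}I_j+C\mu'(2B)\inf_Bu' . \tag{10}$$

*Step 2: quiet bubbles.* Write $j\prec i$ if $j\ne i$ and $j\in\mathcal A(B(\xi_i,20\lambda_i))$. Call $i$ *quiet* if $E(B(\xi_i,20\lambda_i))\le\eta$. We claim that for quiet $i$,
$$I_i\le C(f_i+J_i),\qquad J_i=\sum_{j\prec i}I_j . \tag{11}$$

Take the velocity $X=0$, $a=1$. Multiply (2) by $\chi_i$ and integrate. Since $|Y_i|\le CU_i^{-1/m}$, Lemma 6(iv) and Proposition 7(a) give
$$\Big|\int\Psi\,d(\mu-\mu_i)\Big|\le C\big(f_i+I_i^{1+1/(n-2)}\big),\qquad\Psi(y)=\int\mathcal D_{Y_i,x}G(x,y)\,d\mu_i(x).$$
In flat space $\Psi$ would be $\lambda\partial_\lambda\bar U$. By (7) and the Green's function estimates,
$$\frac\Psi{U_i}=m\,\frac{d(y,\xi_i)^2-\lambda_i^2}{d(y,\xi_i)^2+\lambda_i^2}+O(\delta^c)+o(1).$$
Hence $I_i\le Cf_i+C\lambda_i^{-m}(\mu-\mu_i)(B)$, where $B=B(\xi_i,2\lambda_i)$.

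Suppose $j\ne i$ and $\operatorname{supp}\chi_j$ meets $2B$. Then $U_j\ge c\lambda_i^{-m}$ somewhere in $2B$. Since $D_\delta$ is large, this forces $j\prec i$. For such $j$, Lemma 6(ii) gives $\mu_j(M)\le C\lambda_i^mI_j$.

Take $\mathcal J=\{i\}\cup\{j:j\prec i\}$. Then (10) gives $E(B)\le C(I_i+J_i)$. By Lemma 6(iii), $|B\cap\{\chi_i<1\}|\le C\lambda_i^nI_i^{n/(n-2)}$. So Hölder's inequality gives
$$\lambda_i^{-m}\mu'(B)\le CE(B)^{\frac12+\frac1n}I_i^{1/2}\le C\eta^{1/n}(I_i+J_i).$$
For small $\eta$, (11) follows.

For fixed $j$, the scales of $j$ and of the bubbles $i\succ j$ increase by factors that tend to infinity as $\delta\to0$. Multiply (11) by $\lambda_i^{-\gamma}$ and sum, using $I_i\le1$ for the bubbles that are not quiet. If $\delta$ is small in terms of $\gamma$, the terms $J_i$ are absorbed. Fix such a $\delta$. For any set $\mathcal A$ closed downwards under $\prec$, we obtain
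$$\sum_{\mathcal A}I_i\le C\varepsilon^{-\gamma}\Big(\sum_{\mathcal A}f_i+\#\{i\in\mathcal A\text{ not quiet}\}\Big). \tag{12}$$

*Step 3: large energy needs small bubbles.* We claim that there is a constant $\rho$ with the following property. Suppose $|x|,r\le T^2$, $E(B(x,r))\ge\eta$, and $E(B(y,r/2))\le\eta$ for all $y\in B(x,\rho r)$. Then
$$\sum_{\mathcal J}I_j\ge1/\rho,\qquad\mathcal J=\{j:\xi_j\in B(x,\rho r),\ \lambda_j\le r/40\}.$$

Otherwise take counterexamples with $\rho\to\infty$ and $\rho T\to0$, and rescale to $r=1$. On compact sets, $u\le C$ on the support of every $\chi_j$ with $j\notin\mathcal J$. So $E_{\mathcal J}\le2\eta$ on balls of a fixed small radius. By (6), $u'$ is bounded in $H^1_{\rm loc}$, and it converges weakly to a superharmonic function $v\ge0$.

If $v=0$, then (10) gives $E_{\mathcal J}\to0$ locally, a contradiction. So $u'\ge c>0$ on each compact set.

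We have $\int u'\,d\sum_{\mathcal J}\mu_j=\int\sum_{\mathcal J}u_j\,d\mu'\to0$. Locally, it follows that $\sum_{\mathcal J}\mu_j\to0$, and that $\sum_{\mathcal J}\chi_j$ and $\sum_{\mathcal J}u_j$ tend to $0$ in measure. Since $\mu'$ is bounded in $L^{2n/(n+2)}_{\rm loc}$, we get $u^p\to v^p$ in $L^1_{\rm loc}$.

Thus $v$ is a positive $H^1_{\rm loc}$ solution of $-\Delta v=v^p$. It is smooth by Trudinger's theorem, hence a flat bubble. By (∗), some $z_i$ converges to its parameter, with $I_i\le Ce_i\to0$. Add $i$ to $\mathcal J$. Now $\mu'\to0$ locally, and (10) again gives a contradiction. The claim is proved.

*Step 4: counting.* Let $r(y)\ge c\varepsilon$ be the least radius with $E(B(y,r(y)))=\eta$. Suppose $E(B(x,r))\ge\eta$ with $|x|,r\le T^3$. Starting at $x$, move from $y$ to a point $y'\in B(y,\rho r(y))$ with $r(y')<r(y)/2$ for as long as this is possible. Step 3 applies at the final point. The bubbles it provides are quiet, and so are those below them. By (12),
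$$\mathfrak f(B(x,4\rho r))\ge c\varepsilon^\gamma. \tag{13}$$

Apply (13) to the balls $B(\xi_i,20\lambda_i)$ of the bubbles in $\mathcal A(B_r)$ that are not quiet. A given bubble is counted boundedly often at each dyadic scale. So there are at most $C\ell\varepsilon^{-\gamma}\mathfrak f(B_{Ar})$ such balls. With (12), this gives the first inequality.

If $E(B_r)>\eta$, take a Besicovitch cover of $B_r$ by balls $B(y,r(y))$. The same count gives the second inequality. ∎

## 6. A reflection inequality

Every cut is a convex combination of two cuts with the same ball and $|b|=1$. So we assume $|b|=1$ from now on.

For a cut, let $x^*$ be the reflection of $x$ in $\partial D$, and let $v^*(x)=(r/|x-\mathbf c|)^{n-2}v(x^*)$. A dot denotes the derivative of a function of the $z_i$ along the velocity. For a single cut, $\dot{\bar U}_z=-\mathcal D_K\bar U_z$ if $|z-\mathbf c|<r$, and $\dot{\bar U}_z=0$ otherwise.

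**Lemma 9.** *For every cut:*

*(a) The derivative of $\int\bar U_z\bar U_{z'}^p$ is nonnegative, and $\dot{\bar U}_z\ge0$ outside $D$.*

*(b) Let $\mathcal B$ be a finite nonnegative combination of flat bubbles and a constant. Let $\nu$ be bounded with compact support, and put $\tilde u=\mathcal B+G_0\nu$. Suppose $\nu\ge\psi\tilde u^p\geq 0$, where $\psi\ge0$ is Lipschitz with compact support. Then*
$$\int\dot{\mathcal B}\,\nu+\int_D\mathcal D_K\tilde u\;\nu\ \ge\ \frac1{2^*}\int_{\partial D}|K|\,\psi\,\tilde u^{2^*}-\frac1{2^*}\int_{\mathbb R^n}|K|\,|\nabla\psi|\min(\tilde u,\tilde u^*)^{2^*}.$$

Part (b) is an integrated relative of Schoen's moving-sphere theorem on the convexity of balls [S].

*Proof.* All terms are Möbius invariant. Invert about the zero of $K$ on $\partial D$. After a similarity, $D=\{x_n<0\}$, $K=\partial_n$, and $*$ is reflection in $\{x_n=0\}$. The cut translates the bubbles centred in $D$ towards the others. Bubbles and their convolutions are radially decreasing, so (a) follows.

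For (b), write $\mathcal B=\mathcal B_{\rm in}+\mathcal B_{\rm out}$, according to whether the centres lie in $D$. The constant has become a multiple of a fundamental solution with pole outside $\bar D$, and it belongs to $\mathcal B_{\rm out}$.

Put $\mathcal B^s=\mathcal B_{\rm out}+\mathcal B_{\rm in}^*$. On $D$ both summands are nondecreasing in $x_n$, and $\mathcal B^s\le\min(\mathcal B,\mathcal B^*)$. On $\partial D$ we have $\mathcal B^s=\mathcal B$.

Let $v=G_0\nu$ and $\psi^s(x)=\min(\psi(x),\psi(x^*))$. Both $v$ and $v^*$ are supersolutions of the problem
$$-\Delta\underline v=\underline\nu:=\psi^s(\underline v+\mathcal B^s)^p\ \text{ in }D,\qquad\underline v=v\ \text{ on }\partial D .$$
Monotone iteration from the harmonic extension gives a solution with $\underline v\le\min(v,v^*)$ and $\underline\nu(x)\le\min(\nu(x),\nu(x^*))$. In particular $\partial_n\underline v\ge|\partial_nv|$ on $\partial D$.

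Both $v$ and $\underline v$ lie in $W^{2,s}_{\rm loc}(\bar D)$ for all $s<\infty$, and their gradients are $O(|x|^{1-n})$. The identity
$$\int_D\partial_nv\,(-\Delta v)=\frac12\int_{\partial D}\big(|\nabla_{\rm tan}v|^2-(\partial_nv)^2\big),$$
applied to both functions, gives $\int_D\partial_nv\;\nu\ge\int_D\partial_n\underline v\;\underline\nu$. Also
$$\int\dot{\mathcal B}\nu+\int_D\partial_n\mathcal B\;\nu=\int_D\partial_n\mathcal B_{\rm out}\,\nu(x)+\int_D\partial_n\mathcal B_{\rm in}^*\,\nu(x^*)\ge\int_D\partial_n\mathcal B^s\,\underline\nu .$$
So the left side of (b) is at least $\frac1{2^*}\int_D\psi^s\,\partial_n(\underline v+\mathcal B^s)^{2^*}$. Integrate by parts, and use $\underline v+\mathcal B^s\le\min(\tilde u,\tilde u^*)$. ∎

**Lemma 10.** *Let $\pi$ be the motion of Proposition 3, with $t\le T^9$. Let $\tilde u$ be positive and superharmonic on $\mathbb R^n$, with $\tilde u\le u$ on $B_{T^3}$. Then $\Gamma(x)=\int|K(x)|\min(\tilde u,\tilde u^*)^{2^*}(x)\,d\pi$ satisfies*
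$$\Gamma\le\ell^Cu^{2^*-1/m}\ \text{ on }B_{T^3},\qquad\Gamma\le\ell^Cu\,|x|^{-n}t^{m+1}\ \text{ on }B_{T^3}\setminus B_{T^3/2}.$$

*Proof.* Fix $x$ and $r$. It suffices to bound the integral against $r^{-n}d\mathbf c$, over centres with $D\subset B_{10t}$. Write $\mathbf c=x+\rho\theta$ with $|\theta|=1$. Then $x^*=x+(\rho-r^2/\rho)\theta$.

Suppose $\rho\le2r$, so that $|K|\le Cr$. By superharmonicity and (6), the mean of $\tilde u(x^*)$ over $\theta$ is at most $C|\rho-r|^{-m}$. By Jensen's inequality, the mean of $\min(\tilde u,\tilde u^*)^{2^*}$ is at most
$$C\,u(x)^{2^*-1/m}\min\big(\varepsilon^{-1},(r/\rho)^2|\rho-r|^{-1}\big).$$
Integrating against $r^{1-n}\rho^{n-1}d\rho$ gives $C\ell\,u(x)^{2^*-1/m}$.

Now take one of the $O(\ell)$ dyadic shells with $\rho\ge2r$. There $|K|\le C\rho^2/r$, the map $\mathbf c\mapsto x^*$ is injective with Jacobian comparable to $1$, and $\tilde u^*(x)\le C(r/\rho)^{n-2}u(x^*)$. Since $u=G\mu$,
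$$\mu(B(x,4\rho))\le Cu(x)\rho^{n-2},\qquad|\{u>s\,u(x)\}\cap B(x,2\rho)|\le C\rho^ns^{-n/(n-2)} .$$
The second estimate bounds the integral over the shell by $C(\rho^2/r)\,u(x)^{2^*}$. The first, together with $\min(\tilde u,\tilde u^*)^{2^*}\le u\,(\tilde u^*)^p$, bounds it by $C(r/\rho^2)\,u(x)^2$. The geometric mean of these two bounds is $Cu(x)^{2^*-1/m}$.

For $|x|\ge T^3/2$, use the same pointwise inequality with $\mu(B_{10t})\le Ct^m$. This gives the bound $Cu(x)\,r|x|^{-n}t^m$. ∎

## 7. Proof of Theorem 1

If $W(\bar x)=0$, let $\mathcal Q$ consist of the entries of the matrices $h_\alpha(\xi)$ with $|\alpha|\le m$. Otherwise let $\mathcal Q=\emptyset$. Proposition 3 gives $\beta$. Put $\kappa=\beta/n^2$.

Below, exponents of the form $c\kappa$ have $c=c(n)>0$. Choose $\gamma$ so that $3\gamma$ is smaller than $\kappa/2$ and than each of these finitely many exponents. Then fix $\delta$ and $A$ by Proposition 8.

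### 7.1 Choice of scale

For $t\ge T^{20}$ we have $c\varepsilon^{2m}\le\mathfrak f(B_t)\le C\varepsilon^{-n}$. So every interval of $\log t$ of length at least $c\ell$ in this range contains a $t$ with
$$\mathfrak f(B_{80At})\le CF,\qquad F:=\mathfrak f(B_t). \tag{14}$$
For such a $t$, put $R=10t$ and
$$\mathcal N=\{i\in\mathcal A(B_{8R}):I_i\le\varepsilon^{\kappa/2}\}.$$
We call a quantity *negligible* if it is $O(\varepsilon^{c\kappa}\sum_{\mathcal N}I_i)$. By Proposition 8 and (14), negligible quantities are $o(F)$.

Put $s=T^{10}$. There are two cases.

**Case I: $\mathfrak f(B_s)\ge\varepsilon^\kappa$.** Choose $t\in[T^{10},T^9]$ satisfying (14), so that $F\ge\varepsilon^\kappa$. At most $\varepsilon^{-\kappa}F$ bubbles lie in $\mathcal A(B_{8R})\setminus\mathcal N$. Each has $f_i\le T$ and $\int u\,d\mu_i\le C$. Bubbles outside $\mathcal A(B_{8R})$ have $U_j\le Ct^{-m}$ on $B_{4R}$. Hence
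$$\sum_{\mathcal N\cap\mathcal A(B_t)}f_i=(1-o(1))F,\qquad E_{\mathcal N}(B_{4R})\le C\varepsilon^{-\kappa}F . \tag{15}$$

**Case II: $\mathfrak f(B_s)<\varepsilon^\kappa$.** Let $\mathcal J=\mathcal A(B_{s/A})$. Proposition 8 gives $\sum_{\mathcal J}I_j\le\varepsilon^{\kappa/2}$. It also gives $E_{\mathcal J}(B_{r_0})\le2\eta$, where $r_0$ is a small fixed multiple of $s$.

Put $\alpha_j=(2\eta)^{(1+1/n)^j}$ and $r_{j+1}=\alpha_jr_j$. By (6), the last term of (9) is at most $C(r/r')^m$ when $r\le r'/2$. Induction gives $E_{\mathcal J}(B_{r_j})\le\max(\alpha_j,C\varepsilon^{\kappa/2})$. Hence
$$E_{\mathcal J}(B_r)\le C\varepsilon^{\kappa/2}+C(r/s)^{1/(2n)}\qquad(r\le r_0).$$

By Lemma 6(ii), the points of $\mathcal J$ are $\kappa\ell/n$-separated. So the geodesic segment $\{(0,t):s^2\le t\le s^{3/2}\}$ has a subsegment of length $\kappa\ell/(8n)$ at distance at least $\kappa\ell/(8n)$ from all of them. Choose $t$ in this subsegment satisfying (14).

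Then $\mathcal N=\mathcal A(B_{8R})$, and $U_j\le\varepsilon^{c\kappa}t^{-m}$ on $B_{4R}$ for $j\in\mathcal J\setminus\mathcal N$. So the first part of (15) holds, and
$$E_{\mathcal N}(B_{4R})+\sum_{\mathcal N}I_i\le\varepsilon^{c\kappa}. \tag{16}$$

From now on, sums are over $\mathcal N$. We put $\chi=1-\sum\chi_i$, $\mu'=\chi\mu$ and $u'=G\mu'$. By Proposition 7(b), $e_i\le\varepsilon^{c\kappa}$ for $i\in\mathcal N$. Take the motion of Proposition 3 at scale $t$, and give each bubble the velocity $V(z_i)=(X_i,a_i\lambda_i)$.

### 7.2 The self terms are positive

Suppose $W(\bar x)=0$, and fix a bubble. For an entry $q$ of $h_\alpha$, the corresponding entry of $\dot H$ is
$$dq(X_i)+a_i|\alpha|q=w\,q\log\frac1{|q|\lambda^{|\alpha|}}+o(\ell)\big(|q|+\lambda|\partial_\xi q|\big).$$
Put $\tau=|q|\omega_\alpha/\sqrt f\le1$. The logarithm equals $\log(1/\sqrt f)+\log(1/\tau)+O(\log\ell)$, and $\tau\log(1/\tau)\le1$. With (8), this gives
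$$N\big(\dot H-w\log(1/\sqrt f)\,H\big)=o(\ell)\sqrt f .$$
If $W(\bar x)\neq0$, the same estimate holds because $f\asymp\lambda^4$ and $X_i\to0$.

Divide the velocity by $\log(1/\lambda_i)\asymp\ell$, and apply Proposition 7(c). By the Cauchy–Schwarz inequality and (14), $\sum\sqrt{f_i}\,I_i^{p/2}=o(F)$. Also $w=1$ on $\mathcal A(B_t)$. Therefore
$$\sum\mathcal S_i\ge c\,\ell F . \tag{17}$$

### 7.3 The Pohozaev identity

By (2),
$$\sum\int\mathcal D_{Y_i}u\,d\mu_i+\int\mathcal D_Xu\,d\mu'=-\frac1{2^*}\sum\int(Y_i-X)\cdot\nabla\chi_i\;u^{2^*}.$$
Since $|Y_i-X|\le\ell^C\langle x\rangle_i\le\ell^CU_i^{-1/m}$, the right side is negligible by Lemma 6(iv).

Write $\mathcal K_{Y,Y'}=(\mathcal D_{Y,x}+\mathcal D_{Y',y})G(x,y)$. The left side equals
$$\sum\mathcal S_i+\sum_{i<j}\iint\mathcal K_{Y_i,Y_j}\,d\mu_i\,d\mu_j+\sum_i\iint\mathcal K_{Y_i,X}\,d\mu_i\,d\mu'+\int\mathcal D_Xu'\,d\mu' .$$
Since $X$ is $\ell^C$-Lipschitz,
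$$|\mathcal K_{X,X}|\le\ell^CG,\qquad|\mathcal K_{Y_i,Y_j}|\le\ell^Cd^{1-n}\big(d+\langle x\rangle_i+\langle y\rangle_j\big). \tag{18}$$
The second bound also holds for $\mathcal K_{Y_i,X}$, without the term $\langle y\rangle_j$.

In the two middle sums we make three replacements.

1. Replace each $\mu_i$ by $\bar U_i^p\,1_{B(\xi_i,\lambda_i/T)}\,dx$.
2. On $B_T\times B_T$, replace $G$ by $G_0$ and $Y_i$ by $X_i+a_i(x-\xi_i)$. By (5), the kernels change by at most $T$ times the bounds (18).
3. In the resulting flat integrals, remove the cutoffs introduced in the first replacement.

Each error is negligible. To see this, apply (7), integrating first in $x$ for the term containing $\langle x\rangle_i$, and first in $y$ for the term containing $\langle y\rangle_j$. Then use
$$\sum_{j\ne i}\int U_i\,d\mu_j+\int U_i\,d\mu'=I_i .$$

For a conformal Killing field $K$ we have $(\mathcal D_{K,x}+\mathcal D_{K,y})G_0=0$. So the $(i,j)$ term has become the derivative of $\int\bar U_i\bar U_j^p$. It is nonnegative by Lemma 9(a).

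Let $v_\infty=G(1_{M\setminus B_T}\mu')$. Then $|\nabla v_\infty|\le Cv_\infty/T$ on $B_{T/2}$. So $\mathcal D_{Y_i}v_\infty=(ma_i+O(T))v_\infty$ on $B(\xi_i,\lambda_i/T)$. Since $a_i\ge0$, the interaction of the bubbles with $\mu'$ outside $B_T$ is nonnegative, up to a negligible error.

We conclude that
$$\sum\mathcal S_i+\mathcal R\le o(F),\qquad\mathcal R=\sum\int_{B_T}\big(\dot{\bar U}_i+\mathcal D_X\bar U_i\big)d\mu'+\int\mathcal D_Xu'\,d\mu' . \tag{19}$$
Here $|\dot{\bar U}_i+\mathcal D_X\bar U_i|\le\ell^C\bar U_i$. In view of (17), it remains to prove that $\mathcal R\ge-o(F)$.

### 7.4 Case I

Take $\tau=\varepsilon^{c\kappa}$ with $c$ small, and a large constant $C_1$. Define
$$\mathcal B=(1-\tau)\sum\bar U_i+(1-T)v_\infty(0),$$
$$\nu=(1-C_1T)\chi u^p1_{B_T},\qquad\psi=(1-C_1T)\chi\,\zeta(|x|/T^3).$$
By Lemma 6(i) and (5), the function $\tilde u=\mathcal B+G_0\nu$ satisfies
$$0\le u-\tilde u\le C\tau\sum U_i+CTu\qquad\text{on }B_{T^3}. \tag{20}$$
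In particular $\nu\ge\psi\tilde u^p$.

By (5) and (18), $\mathcal R$ differs from $\int(\dot{\mathcal B}+\mathcal D_X\tilde u)\nu$ by a negligible term plus $O(\ell^CTE_{\mathcal N}(B_R))$. The latter is $o(F)$ by (15).

Since $X=\int1_DK\,d\pi$, we have $\operatorname{div}X=\int1_D\operatorname{div}K\,d\pi-\varpi$. Here $\varpi$ is the density of the measure $\int|K|\,dS_{\partial D}\,d\pi$, and $0\le\varpi\le\ell^C1_{B_R}$. Integrating Lemma 9(b) against $\pi$ therefore gives
$$2^*\int(\dot{\mathcal B}+\mathcal D_X\tilde u)\,\nu\ \ge\ -\int\varpi\,\tilde u\,(\nu-\psi\tilde u^p)-\int|\nabla\psi|\,\Gamma .$$

The first integral on the right is at most $\ell^C\int_{B_R}(u-\tilde u)\,d\mu'$. This is $o(F)$ by (20) and (15). By Lemma 10, Lemma 6(iv) and (6), the second is at most
$$\ell^C\sum I_i^{1+1/(n-2)}+\ell^C(t/T^3)^{m+1}.$$
This is also $o(F)$, because $F\ge\varepsilon^\kappa$. Hence $\mathcal R\ge-o(F)$.

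### 7.5 Case II

Let $\mathsf V=\chi u^{p-1}1_{B_{4R}}$. By (16), $\|\mathsf V\|_{L^{n/2}}\le\varepsilon^{c\kappa}$. Also $\mathsf V\le C\varepsilon^{-2}$. Splitting the integral at distance $\varepsilon^2$ gives $\sup G\mathsf V\le\varepsilon^{c\kappa}$. The inequality
$$G(x,y)G(y,y')\le CG(x,y')\big(G(x,y)+G(y,y')\big)$$
then shows that $G(\mathsf V\,G\nu)\le\varepsilon^{c\kappa}G\nu$ for every positive measure $\nu$.

Where $\chi>0$ we have $u\le C(u-u_i)$. Hence
$$\int_{B_{4R}}u_i\,d\mu'\le C\int\mathsf V\,u_i(u-u_i)\le\varepsilon^{c\kappa}I_i . \tag{21}$$
Outside $B_{4R}$ we have $X=0$ and $\dot{\bar U}_i\ge0$. So the first sum in $\mathcal R$ is nonnegative, up to a negligible error.

It remains to treat $\int\mathcal D_Xu'\,d\mu'=\frac12\iint\mathcal K_{X,X}\,d\mu'\,d\mu'$. Let $M_0=C_2\inf_{B_{4R}}u'$, with $C_2$ a large constant. Then $u'\ge cM_0$ on $B_{8R}$. With (16), this gives
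$$M_0\,\mu_i(M)\le CI_i,\qquad M_0^{2^*}t^n\le C\int_{B_{4R}}u'\,d\mu\le\varepsilon^{c\kappa}. \tag{22}$$

On $B_{2R}$, the potential of $\mu'$ outside $B_{4R}$ is at most $M_0/4$. The potential of $\mu'$ inside $B_{4R}$ is $G(\mathsf Vu)\le u/4$. So $u\le2\sum u_i$ on $B_{2R}\cap\{u>M_0\}$.

Let $\mu^+$ be the restriction of $\mu'$ to that set. By (21), $\int u\,d\mu^+$ is negligible. By (18), we may therefore replace $\mu'$ and $u'$ by $\mu''=\mu'-\mu^+$ and $u''=G\mu''$.

On $B_R$ we have $u''+t|\nabla u''|\le CM_0$. Indeed, the mass outside $B_{2R}$ contributes at most $C\inf_{B_R}u'\le CM_0$. The mass inside contributes at most $CM_0^pt^2\le M_0$. On $B_R$ we also have
$$\big|\chi1_{\{u\le M_0\}}u^p-(u'')^p\big|\le CM_0^{p-1}(u-u'').$$
This is the mean value theorem where $\chi=1$ and $u\le M_0$. Elsewhere it follows from $u\le2\sum u_i\le2(u-u'')$.

By (2), $\int(u'')^p\,\mathcal D_Xu''=0$. Therefore
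$$\Big|\int\mathcal D_Xu''\,d\mu''\Big|\le\ell^CM_0^p\int_{B_R}(u-u'')\le\ell^C\,M_0^{p-1}t^2\cdot M_0\Big(\sum\mu_i(M)+\mu^+(M)\Big).$$
This is negligible by (22), since $M_0^{p-1}t^2=(M_0^{2^*}t^n)^{2/n}$ and $M_0\mu^+(M)\le\int u\,d\mu^+$. Hence $\mathcal R\ge-o(F)$.

In both cases (17) and (19) give $c\,\ell F\le o(F)$, with $F>0$. This contradiction proves Theorem 1. ∎
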